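\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\sph}{{\mathbb S}}
\newcommand{\ball}{{\mathbb B}}
\newcommand{\Zz}{{\mathcal Z}}
\newcommand{\Uu}{{\mathcal U}}
\newcommand{\Vv}{{\mathcal V}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\veps}{\varepsilon}

\begin{document}

\title{Polynomial foliations of codimension greater than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thurston proved that a plane field of codimension $q\geq2$ with trivial normal bundle is homotopic to a smooth foliation. We show that on a closed submanifold of $\R^N$ of dimension at least six the foliation can be defined by a polynomial $q$-form. As a consequence, for $q\leq n/2$ we determine when the round $n$-sphere has a nonsingular polynomial foliation of codimension $q$. The foliations are pullbacks of flows on $\R^{q+1}$, and the main step is a method for cancelling zeros of a vector field that are separated by the critical values of a map.
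\end{abstract}

\maketitle

\section{Introduction}

Many objects of differential topology have real algebraic representatives. By the theorems of Nash and Tognoli \cite{na,to}, every closed manifold is diffeomorphic to a nonsingular real algebraic set. On such a set, structures defined by open conditions, such as frame fields and contact forms, can be made polynomial by Weierstrass approximation. Foliations are harder to treat, because integrability is an overdetermined system of differential equations and is destroyed by a general perturbation.

In the smooth category the existence problem was solved by Thurston. The following is the case of his theorem in which no hypothesis on Haefliger structures is needed.

\begin{thm}[{\cite{th}}]\label{thurston}
On a closed manifold, every plane field of codimension $q\geq 2$ with trivial normal bundle is homotopic to the tangent field of a smooth foliation.
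\end{thm}

Some condition on the normal bundle is necessary, by Bott's vanishing theorem \cite{bo}. Other proofs were given by Eliashberg and Mishachev \cite{em2} and by Meigniez \cite{me}; see also \cite{mv}. These constructions fill certain holes with models whose holonomy is the identity on an open set without being the identity. The resulting foliations are therefore not real analytic, let alone algebraic.

Let $M\subset\R^N$ be a closed smooth submanifold of dimension $n$. We call a foliation of $M$ of codimension $q$ \textit{polynomial} if there is a $q$-form on $\R^N$ with polynomial coefficients whose restriction to $M$ vanishes nowhere and has the tangent field of the foliation as its kernel. When $M$ is a nonsingular real algebraic set, the tangent field is then an algebraic subbundle of $TM$. The leaves are not required to be algebraic.

\begin{prob}[Algebraic existence problem]\label{problem}
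Does Theorem \ref{thurston} hold for polynomial foliations? In particular, in which codimensions does the round sphere $\sph^n$ have a polynomial foliation?
\end{prob}

The standard examples are line fields, algebraic fibrations such as the Hopf maps, locally free algebraic actions, and foliations derived from these. For open manifolds there is a general method, due to Phillips, Gromov and Haefliger \cite{ph,gr,ha2}: one pulls back a fixed foliation by a transverse map. For closed manifolds and leaves of dimension at least two, we know of no general existence theorem for polynomial foliations. In codimension one there can be none.

\begin{example}\label{haefliger}
Haefliger \cite{ha1} proved that a closed manifold with finite fundamental group has no real analytic foliation of codimension one. Thus $\sph^3$, although parallelizable, has no polynomial foliation of codimension one.
\end{example}

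We show that in dimension $n\geq6$ codimension one is the only exception.

\begin{thm}\label{main}
Let $M\subset\R^N$ be a closed submanifold of dimension $n$, and let $\tau$ be a plane field on $M$ of codimension $q$ with trivial normal bundle. Suppose that $2\leq q<n$ and $(n,q)\neq(4,2),(5,3)$. Then $\tau$ is homotopic to the tangent field of a polynomial foliation.
\end{thm}

The submanifold $M$ is not moved, so the theorem applies to every compact nonsingular real algebraic set with its given algebraic structure. We do not know whether it holds for the two excluded pairs.

\begin{cor}\label{spheres}
Let $1\leq q\leq n/2$. The unit sphere $\sph^n$ has a polynomial foliation of codimension $q$ if and only if $q\geq2$ and $\sph^n$ has $q$ pointwise independent vector fields. Moreover, $\sph^7$ has polynomial foliations of each codimension $2,\ldots,6$.
\end{cor}

The number of independent vector fields on $\sph^n$ was determined by Adams \cite{ad}. Theorem \ref{main} follows from a statement about smooth maps, which says that the pullback method works on closed manifolds when the target carries a suitable flow.

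\begin{thm}[Pullbacks of flows]\label{flow}
Let $M$ be a closed $n$-manifold and $\tau$ a plane field of codimension $q$ with trivial normal bundle, where $2\leq q<n$. Suppose that $q\geq4$ or $n-q\geq3$. Then there are a nowhere zero vector field $Z$ on $\R^{q+1}$ and a smooth map $g:M\to\R^{q+1}$, transverse to the orbits of $Z$, such that $dg^{-1}(\R Z)$ is homotopic to $\tau$.
\end{thm}

The conditions on the pair $(g,Z)$ are open and integrability is automatic, so both $g$ and $Z$ can be replaced by polynomials. To construct the pair we start, as in \cite{em2}, from a wrinkled map. In \S\ref{general} we obtain $Z$ outside finitely many balls, in which the critical values of $g$ form a normal crossing. An extension of $Z$ to such a ball has zeros, separated from each other by the critical values. In \S\ref{reversing} and \S\ref{walls} we describe modifications of $g$ that allow these zeros to be cancelled. The proofs are completed in \S\ref{final}.

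\section{Preliminaries}

We fix terminology and state the known results that the proof uses. Throughout, $p:=n-q$ and $m:=q+1$. Vector fields need only be continuous.

\subsection{Cooriented maps}

A \textit{formal pair} $(L,\nu)$ on a manifold $V$ consists of a continuous fibrewise linear map $L:TV\to\R^m$ and a continuous map $\nu:V\to\R^m$ such that
$$
L(T_xV)+\R\nu(x)=\R^m\quad\text{for all }x\in V.
$$
A point $x$ is \textit{critical} if $L(T_xV)\neq\R^m$. Its \textit{conormal} is the covector $\xi_x$, unique up to a positive factor, that vanishes on $L(T_xV)$ and is positive on $\nu(x)$. A \textit{cooriented map} $(g,\nu)$ is a smooth map $g:V\to\R^m$ together with $\nu$ such that $(dg,\nu)$ is a formal pair. We use the same terms for the target $\R^2$.

A vector $v$ is \textit{positive} at $x$ if $x$ is not critical or $\xi_x(v)>0$. This condition is open in $(x,v)$ and convex in $v$. A map $\zeta:V\to\R^m$ is positive if $\zeta(x)$ is positive at $x$ for every $x$. A vector field $Z$ on the target is positive if $Z\circ g$ is. We define \textit{nonnegative} in the same way.

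If $\zeta$ is positive and nowhere zero, then $L^{-1}(\R\zeta)$ is a plane field of codimension $m-1$. If $V$ is compact and $\zeta$ is nonnegative and nowhere zero, we write $[L,\zeta]$ for the homotopy class of $L^{-1}(\R(\zeta+\veps\nu))$, with $\veps>0$ small. This class does not change under homotopies of such triples $(L,\nu,\zeta)$. We abbreviate $[dg,\zeta]$ to $[g,\zeta]$.

\subsection{Two $h$-principles}

We use the wrinkling theorem of Eliashberg and Mishachev in the following form.

\begin{thm}[{\cite{em1}, see also \cite[\S4]{em4}}]\label{wrinkling}
Let $M$ be a closed manifold of dimension $n\geq q$. Every fibrewise surjective linear map $TM\to\R^q$ is homotopic, through such maps, to one of the form $df+v\,du$, where $f,v:M\to\R^q$ and $u:M\to\R$ are smooth.
\end{thm}

Indeed, their theorem gives a homotopy to the regularized differential of a wrinkled map $f$. Such a map is a submersion outside finitely many disjoint charts, in which
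$$
f(y,z,x)=\big(y,\ z^3+3(|y|^2-1)z+Q(x)\big)
$$
with $Q$ a nondegenerate quadratic form. The regularization changes only the $z$-derivative of the last component, and only on a compact subset of each chart. It is enough to take $u=z$ near these compact sets.

The second result is Gromov's local $h$-principle for submersions, in its relative and $C^0$-dense form. We apply it near $\R^k\times\{0\}$ in $\R^k\times\R$, with $\nu$ as the derivative in the last variable.

\begin{thm}[{\cite[\S2.2]{gr}, \cite[\S7.2]{em3}}]\label{gromov}
Let $e:\R^k\to\R^2$ be a smooth map and $(L,\nu)$ a smooth formal pair on $\R^k$. Suppose that $L=de$ near a closed subpolyhedron $K$ with bounded complement. For every $\eta>0$ there is a cooriented map $(e',\nu')$ such that $|e'-e|<\eta$, $e'=e$ on $K$, and $(de',\nu')$ is homotopic to $(L,\nu)$ through formal pairs, relative to $K$.
\end{thm}

\subsection{Indices}

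Let $\Omega\subset\R^m$ be open, and let $Z$ be a vector field on $\overline\Omega$ whose zeros form a compact subset of $\Omega$. We denote its total index by $\ind(Z,\Omega)$. The index is unchanged by compactly supported homotopies without zeros on $\partial\Omega$. If $\Omega$ is connected and the index is zero, then by Hopf's theorem all zeros can be removed by changing $Z$ on a compact subset of $\Omega$.

\section{Cooriented maps in general position}\label{general}

In this section we solve the problem outside finitely many balls of the target. Let $u$ denote the last coordinate of $\R^m$.

\begin{prop}\label{start}
Let $\tau$ be a plane field of codimension $q<n$ with trivial normal bundle on a closed $n$-manifold $M$. There are a cooriented map $(g,\nu):M\to\R^m$ and finitely many disjoint closed balls $D\subset\R^m$ with the following properties.
\begin{itemize}
\item[(i)] $du(\nu)>0$, and $[g,\nu]$ is the class of $\tau$.
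\item[(ii)] Near the complement of the interiors of the balls there is a positive vector field $Z$ with $du(Z)>0$.
\item[(iii)] Each $D$ is a round ball about the origin in local coordinates $(a_1,\ldots,a_m)$. For some $2\leq k\leq m$, the critical points over $D$ lie in disjoint charts $U_1,\ldots,U_k$ of the form $\ball^q\times\ball^p$. On $U_i$ the map $g$ is
$$
(w,x)\longmapsto (w,a_i)=(w,Q_i(x)),
$$
and the conormal is $da_i$. Here $w$ denotes the coordinates other than $a_i$, the form $Q_i$ is a nondegenerate quadratic form, and $\ball^q$ has larger radius than $D$.
\end{itemize}
\end{prop}

\begin{proof}
{\sc Step 1. The map.} Apply Theorem \ref{wrinkling} to a surjection $TM\to\R^q$ with kernel $\tau$, and put $g:=(f,u)$ and $\nu:=(-v,1)$. Modulo $\R\nu$, the map $dg$ is $df+v\,du$. Hence $(g,\nu)$ is cooriented and satisfies (i). This remains true, with the same $\nu$, after a small perturbation of $g$.

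\noindent{\sc Step 2. General position.} We perturb $g$ using the multijet transversality theorem \cite[Ch.II]{gg}. The ordered $k$-tuples of distinct critical points with a common image then form a manifold $S_k$ of dimension
$$
k(m-1)-(k-1)m=m-k.
$$
In particular, $S_k$ is empty for $k>m$. Linear dependence of $k$ conormals is a condition of codimension $m-k+1$, so the conormals of every tuple in $S_k$ are independent.

The condition that their span contain $du$ has codimension $m-k$, so it defines a discrete set $E_k\subset S_k$. Each of the following requirements adds at least one to the codimension: that one of the points is not a fold point, or that the fibre contains a further critical point. Thus a tuple in $E_k$ consists of fold points and contains all the critical points of its fibre.

\noindent{\sc Step 3. The balls.} Call $z\in\R^m$ \textit{good} if some vector $v$ with $du(v)>0$ is positive at all points of $g^{-1}(z)$, and \textit{bad} otherwise. Since $M$ is compact, the bad values form a compact set.

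Let $x_1,\ldots,x_k$ be the critical points over a bad value $z$. We have $k\geq2$, because for $k=1$ the vector $\nu(x_1)$ would show that $z$ is good. The covectors $du,\xi_{x_1},\ldots,\xi_{x_k}$ are dependent, so $(x_1,\ldots,x_k)\in E_k$. By {\sc Step 2}, the $x_i$ are fold points and $du$ is not in the span of a proper subfamily of their conormals. Therefore a bad value close to $z$ has exactly one critical preimage close to each $x_i$, and these form a tuple in $E_k$. As $E_k$ is discrete, $z$ is an isolated bad value.

Thus there are finitely many bad values. Near each one, choose coordinates in which the $k$ sheets of critical values are $\{a_i=0\}$, with conormals $da_i$. The Morse lemma with parameters gives (iii) for a small ball $D$. A partition of unity on the set of good values gives (ii).
\end{proof}

\section{Reversing the coorientation of a fold}\label{reversing}

A positive vector field crosses a sheet of folds in only one direction. The next lemma modifies the map so that a strip of the sheet is crossed in the opposite direction. It is needed only for $q=2,3$, and it is the only place where the hypothesis $p\geq3$ is used.

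Let $Q$ be a nondegenerate quadratic form on $\R^p$, and let $(s,a)$ be coordinates on $\R^2$. The standard fold $e(s,x):=(s,Q(x))$ is cooriented by $\partial_a$. Put
$$
K_\delta:=[-2,2]\times\{|x|\leq\delta\},\qquad R_\delta:=[-2,2]\times[-\delta,\delta].
$$

\begin{lem}\label{reverse}
Let $p\geq3$ and $\delta>0$. There is a cooriented map $(e',\nu'):\R\times\R^p\to\R^2$ such that:
\begin{itemize}
\item[(i)] $e'=e$ outside $K_\delta$, and $e'(K_\delta)\subset R_\delta$ if $\delta$ is small;
\item[(ii)] $(de',\nu')$ is homotopic to $(de,\partial_a)$ through formal pairs, by a homotopy that is stationary outside $K_\delta$;
\item[(iii)] every critical point over $\{|s|\leq1\}$ has conormal $-da$;
\item[(iv)] there is a positive vector field $Y$ on $\R^2$, possibly with zeros.
\end{itemize}
\end{lem}

\begin{proof}
Identify the value of a formal pair $(L,\nu)$ with the two independent covectors $(L_1+\nu_1dt,\ L_2+\nu_2dt)$ on $\R^{p+1}\times\R$. The space $\Vv$ of such pairs of covectors is homotopy equivalent to an $\sph^p$-bundle over $\sph^{p+1}$. Hence it is $(p-1)$-connected, and $\pi_p(\Vv)$ is generated by the class $\gamma$ of the fibre. If either covector is fixed and the other varies with degree $d$ in the quotient by it, the resulting class is $\pm d\gamma$. The standard fold corresponds to $\Phi_0:=(ds,\ dQ+dt)$.

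\noindent{\sc Step 1. The map near a hypersurface.} Let $j\in\{1,2\}$. Choose a function $h$ on $\R^{p+1}$, equal to $s$ outside the ball of radius $1/2$ and having $0$ as a regular value, such that $\{h\leq0\}$ is a half-space with a trivial $j$-handle attached. The hypersurface $W:=h^{-1}(0)$ is the connected sum of $\R^p$ and $\sph^j\times\sph^{p-j}$. It is connected because $p\geq3$. The map $dh:W\to\R^{p+1}\setminus\{0\}$ is constant at infinity, and has degree $(-1)^j$ by the Poincar\'e--Hopf theorem.

Choose product coordinates $(h,\pi)$ on a tubular neighbourhood of $W$, where $\pi$ is a retraction onto $W$ with $\pi(s,x)=(0,x)$ for $|x|\geq1$. Regard $Q$ as a function on $\R^{p+1}$ and put $e_1:=(h,Q\circ\pi)$. Let $\lambda(x)$ be a smooth function equal to $-1$ for $|x|\leq3$ and to $1$ for $|x|\geq4$. The critical points of $e_1$ lie in $\{|x|\leq1\}$. Thus $(e_1,\lambda\partial_a)$ is cooriented, and all its conormals are $-da$. It corresponds to
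$$
\Phi_1:=(dh,\ d(Q\circ\pi)+\lambda\,dt).
$$

\noindent{\sc Step 2. Choice of the handle.} We claim: \textit{For one value of $j$, the maps $\Phi_1|_W$ and $\Phi_0|_W$ are homotopic with compact support.} Since $W$ is a connected oriented $p$-manifold, the only obstruction is the difference class in $H^p_c(W;\pi_p(\Vv))=\pi_p(\Vv)$.

Let $\psi(x)$ be equal to $0$ for $|x|\leq1$ and to $1$ for $|x|\geq2$, and put
$$
\Phi_2:=(dh,\ \psi\,dQ+\lambda\,dt),\qquad \Phi_3:=(ds,\ \psi\,dQ+\lambda\,dt).
$$
The segment from $\Phi_1$ to $\Phi_2$ stays in $\Vv$, because they differ only where $\lambda=-1$. The maps $\Phi_2$ and $\Phi_3$ differ only where their second covector is $-dt$, so their difference class is $\pm(-1)^j\gamma$.

The map $\Phi_3$ is linearly homotopic to $(ds,\ dQ+\lambda\,dt)$. On $\R^p$, the linear homotopy from $dQ+\lambda\,dt$ to $dQ+dt$ has exactly one zero, which is nondegenerate. The projection $W\to\R^p$ has degree one, so the difference class of $\Phi_3$ and $\Phi_0$ is $\pm\gamma$. Neither of the two undetermined signs depends on $j$. Hence the sum vanishes for one value of $j$, as claimed.

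\noindent{\sc Step 3. Extension.} Let $\eta>0$ be small. By homotopy extension there is a formal pair on $\R^{p+1}$ that equals $\Phi_1$ near $\{|h|\leq3\eta\}$ and is homotopic to $\Phi_0$ with compact support. Extend $e_1$ from a neighbourhood of that set to a map with first component $h$ that equals $e$ outside a compact set.

Theorem \ref{gromov} gives a cooriented map $(e',\nu')$ whose first component $h'$ satisfies $|h'-h|<\eta$. It equals $(e_1,\lambda\partial_a)$ on $\{|h|\leq3\eta\}$ and is standard outside a compact set. In particular, all its conormals over $\{|s|\leq\eta\}$ are $-da$.

Choose $R$ so large that the modification and its formal homotopy are supported in a compact subset of $\{|s|<R,\ |x|<R,\ |h'|<R\}$. The open set
$$
O:=\{\eta<|h'|<R,\ |x|<R\}
$$
contains all critical points over $\{\eta<|s|<R\}$. Perturb $e'|_O$ slightly in the strong Whitney topology, keeping its image in this region. As in Proposition \ref{start}, we may arrange that critical points in $O$ with a common image have independent conormals.

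Every value of $e'$ now admits a vector that is positive at all its preimages. The same vector works at nearby values, since $e'$ is proper on its critical set. A partition of unity gives $Y$.

Finally, reparametrize $s$ in both source and target so that $\pm\eta$ and $\pm R$ become $\pm1$ and $\pm2$. Then rescale $x$ by a small factor $r$ and $a$ by $r^2$. These changes preserve $e$ and give (i)--(iv).
\end{proof}

\section{Vector fields adapted to walls}\label{walls}

We now treat the extension problem in the balls of Proposition \ref{start}. This section takes place entirely in the target. Its result is Proposition \ref{fill}.

\subsection{Walls and gates}

A \textit{wall} is a cooriented hypersurface. The following definition describes a sheet of folds to which Lemma \ref{reverse} has been applied with $\delta$ very small. It is related to the classical notion of a Birkhoff section, a surface transverse to a flow and bounded by periodic orbits.

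\begin{defn}
Suppose that a wall coincides in some region with a coordinate hyperplane $\{a=0\}$, cooriented by $da$. A \textit{gate} in that region is a subset $C\times[-2,2]$ of an embedded collar $C\times(-3,3)\subset\{a=0\}$, with coordinates $(c,s)$. Here $C$ is a closed $(q-1)$-manifold equipped with a vector field $\Theta$ and a $1$-form $\theta$ such that $\theta(\Theta)>0$. The \textit{core} of the gate is $\{|s|<1\}$, and its \textit{rim} is $\{1\leq|s|\leq2\}$.

A vector field $Z$ is \textit{adapted} to a wall with disjoint gates if:
\begin{itemize}
\item it crosses the wall positively outside the gates;
\item it crosses the wall negatively on the cores;
\item on the rims it is tangent to the manifolds $C\times\{s\}$, and $\theta(Z)>0$.
\end{itemize}
\end{defn}

These conditions are convex and exclude zeros on the wall. We extend $\Theta$ to a neighbourhood of a gate using the coordinates $(c,s,a)$.

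\subsection{Changing the indices at a double crossing}

Give $\R^m$ coordinates $(a,b,y)$ with $y\in\R^{q-1}$. Consider the walls $A:=\{a=0\}$ and $B:=\{b=0\}$, and the field $Z_0:=\partial_a+\partial_b$.

\begin{lem}\label{model}
Let $q\geq2$ and $d\in\{1,-1\}$. One can move $B$ to a wall $B'$ by a compactly supported isotopy, and choose gates and a vector field $Z$, so that:
\begin{itemize}
\item[(i)] If $q\geq4$ there are no gates. If $q=3$ there is at most one gate, on $A$. If $q=2$, then $B'=B$, each wall has one gate, and the two rims are disjoint.
\item[(ii)] For all signs $\sigma,\sigma'$, the set $\Omega_{\sigma\sigma'}$ of points on side $\sigma$ of $A$ and side $\sigma'$ of $B'$ is connected.
\item[(iii)] $Z$ is adapted to both walls, equals $Z_0$ outside a compact set, and satisfies $\ind(Z,\Omega_{\sigma\sigma'})=\sigma\sigma'd$.
\end{itemize}
\end{lem}

\begin{proof}
{\sc Step 1. Reduction to one index.} Each wall separately admits a nowhere zero adapted field that equals $Z_0$ at infinity. For a wall without gates, push $Z_0$ forward by the isotopy. For $A$ with a gate, take
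\begin{equation}\label{single}
\kappa\Theta+(1-\kappa)Z_0+\veps\psi\,\partial_a.
\end{equation}
Here $\kappa$ is a cutoff function equal to $1$ on the gate and $\veps>0$ is small. The function $\psi$ has compact support, is negative on the core and is zero on the rim. On the rest of $A$ it is nonnegative, and positive where $\kappa=1$. A gate on $B$ is treated in the same way.

By convexity, any adapted field that equals $Z_0$ at infinity has index zero on each side of each wall. It is therefore enough to obtain $\ind(Z,\Omega_{++})=d$.

\noindent{\sc Step 2. The case $q\geq4$, and the case $q=3$, $d=-1$.} Use the coordinates $(w,a)$, where $w:=(a+b,y)$. Then $B=\{a=w_1\}$, and its positive side is $\{a<w_1\}$.

Let $2\leq\mu\leq q-1$. By creating a cancelling pair of critical points, choose a Morse function $\beta$ on $\R^q$ that equals $w_1$ outside a compact set and has exactly two critical points: one of index $\mu$ with positive value, and one of index $\mu-1$ with negative value. Since $\beta$ has no local extrema, $\{\beta>0\}$ and $\{\beta<0\}$ have no bounded components, so they are connected. Put $B':=\{a=\beta(w)\}$. The four regions are
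$$
\Omega_{++}=\{0<a<\beta\},\quad \Omega_{--}=\{\beta<a<0\},\quad \{a>\max(0,\beta)\},\quad\{a<\min(0,\beta)\},
$$
and they are connected. Consider the field
$$
\nabla\beta+F\partial_a,\qquad F:=\tfrac12\big(|\nabla\beta|^2+\beta^2\big)-a\beta.
$$
Both $da$ along $A$ and $d\beta-da$ along $B'$ take the value $\frac12(|\nabla\beta|^2+\beta^2)>0$ on this field. Define $Z$ by interpolating linearly between it and $Z_0$ outside a large ball. The interpolation creates no zeros in $\overline{\Omega}_{++}$, because there $dw_1$ is positive on both fields.

The only zero in $\Omega_{++}$ is $(w_0,\beta(w_0)/2)$, where $w_0$ is the critical point of index $\mu$. The linearization is block triangular and $\partial_aF=-\beta(w_0)<0$. Hence
$$
\ind(Z,\Omega_{++})=(-1)^{\mu+1}.
$$
The choice $\mu=2$ gives $d=-1$ for $q\geq3$, and $\mu=3$ gives $d=1$ for $q\geq4$.

\noindent{\sc Step 3. The case $q=3$, $d=1$.} Now put $w:=(b-a,y)$. Then $B=\{a=-w_1\}$, its positive side is $\{a>-w_1\}$, and $Z_0=\partial_a$ in the coordinates $(w,a)$.

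In the part $\{w_1<0\}$ of $A=\R^3$, rotate a round planar annulus about an axis to obtain a collar $C\times(-3,3)$. Here $C$ is a torus and $s$ increases outwards. Let $\Theta$ generate the rotation and let $\theta$ be the angular form. This defines a gate.

In the annulus take the product of an arc with $\{0\leq s\leq5/2\}$, round its corners, and rotate it to obtain a solid torus. Attach to this solid torus a small trivial $1$-handle inside the core. Then join it to $\{w_1\geq0\}$ by a thin tube that misses the gate. We obtain a smooth closed domain $P$ such that:
\begin{itemize}
\item $P$ and its complement are connected;
\item along the rim, $\partial P$ is transverse to the tori $C\times\{s\}$;
\item $P_0:=P\cap\{|s|\leq1\}$ is a handlebody of genus two, with corners.
\end{itemize}
Write $P=\{\beta\geq0\}$, where $0$ is a regular value of $\beta$ and $\beta=w_1$ at infinity. Put $B':=\{a=-\beta(w)\}$. Then (ii) holds as in {\sc Step 2}.

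On a neighbourhood $G$ of the gate in $A$, choose a smooth vector field $X$ with nondegenerate zeros such that $d\beta(X)>0$ on $\partial P$. By the second property of $P$, we may also require that on the rim $X$ is tangent to the tori and $\theta(X)>0$. Along $\partial P_0$ the field $X$ is nonzero and is either inward or tangent. After a small tilt it points inwards everywhere, so its total index in $P_0$ is $-\chi(P_0)=1$.

Since $B'$ is transverse to $A$, we may shrink $G$ and choose coordinates $(w',a)\in G\times(-a_0,a_0)$, with $w'=w$ on $A$, in which $B'=\{\beta(w')=0\}$. Let $Z_1$ be a field that crosses both walls positively, equals $X+\partial_a$ in this chart, and equals $Z_0$ at infinity. The field $Z_0$ also crosses both walls positively, so $\ind(Z_1,\Omega_{++})=0$.

Choose a smooth $F_0:G\to[-\frac12,1]$ that is negative on the core, zero on the rim, positive elsewhere, and equal to $1$ outside a compact subset of $G$. In the chart, replace $Z_1$ by
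$$
Z:=X+\min\{1,\ F_0(w')+2|a|/a_0\}\,\partial_a.
$$
This field is adapted to both walls. Each zero of $X$ in $P_0$ produces one new zero in $\Omega_{++}$, of the same index, and there are no other new zeros in $\Omega_{++}$. Thus $\ind(Z,\Omega_{++})=1$.

\noindent{\sc Step 4. The case $q=2$.} Take $B'=B$, so that (ii) is clear. Consider the circles
\begin{align*}
\Gamma_A&:\ b^2+(y+1)^2=4, & \Gamma'_A&:\ (b+d)^2+(y+1)^2=\tfrac14 &&\text{in }A,\\
\Gamma_B&:\ a^2+(y-1)^2=4, & \Gamma'_B&:\ (a+d)^2+(y-1)^2=\tfrac14 &&\text{in }B.
\end{align*}
On each wall, the rim consists of two thin bands of concentric circles around the given ones, and the core is the annulus between the bands. Orient the circles in $A$ so that $y$ increases where $b$ is largest. Orient those in $B$ so that $y$ increases where $a$ is smallest. This specifies the direction of $\Theta$.

The circles $\Gamma'_A$ and $\Gamma'_B$ miss the line $A\cap B$. The other two meet it as follows:
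$$
\begin{array}{c|c|c|c}
\text{circle}&y&\text{position in the other wall}&\Theta\text{ crosses that wall}\\ \hline
\Gamma_A&-3&\text{outside the gate}&\text{positively}\\
\Gamma_B&-1&\text{in the core}&\text{negatively}\\
\Gamma_A&1&\text{in the core}&\text{negatively}\\
\Gamma_B&3&\text{outside the gate}&\text{positively}
\end{array}
$$
Thus the rims are disjoint, and near each rim a field of the form \eqref{single} is adapted to both walls. Near any other point, one of the fields $\pm\partial_a\pm\partial_b$ is adapted to both. A partition of unity gives a smooth adapted field $Z$ that equals $Z_0$ at infinity.

To compute the index, perturb the normal component of $Z$ near the rims so that, along each wall, it vanishes exactly on the two given circles, and does so transversally. We count the points of $\partial\Omega_{++}$ where $Z=(Z_a,Z_b,Z_y)$ is a positive multiple of $\partial_y$. On $A\cup B$ there are four such points, one on each circle.

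At such a point of $A\cap\partial\Omega_{++}$ we have $\partial_yZ_a=0$. The boundary orientation is $(\partial_y,\partial_b)$, so the local degree is the sign of
$$
\det\frac{\partial(Z_a,Z_b)}{\partial(y,b)}=-\partial_bZ_a\,\partial_yZ_b.
$$
Let $\sigma$ be the sign of the $b$-coordinate of the point relative to the centre of its circle. Since $Z$ is tangent to the circle, $\partial_yZ_b$ has sign $-\sigma$. Since $Z_a<0$ on the core, $\partial_bZ_a$ has sign $\sigma$ on the outer circle and $-\sigma$ on the inner one. The local degree is therefore $1$ on an outer circle and $-1$ on an inner one, whatever its orientation. Exchanging $a$ and $b$ gives the same rule on $B$.

The point on $\Gamma_A$ lies in $\partial\Omega_{++}$, and the point on $\Gamma_B$ does not. The points on $\Gamma'_A$ and $\Gamma'_B$ lie in $\partial\Omega_{++}$ exactly when $d=-1$. Hence the index is $1$ for $d=1$, and $1-2=-1$ for $d=-1$.
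\end{proof}

\subsection{Cancelling the zeros}

Let $D$ and $Z$ be as in Proposition \ref{start}, and put $A_i:=D\cap\{a_i=0\}$ for $i=1,\ldots,k$. Take an interior point of $D$ that lies on exactly two walls $A_i,A_j$. To \textit{insert a model} there means to modify these two walls by a rescaled copy of Lemma \ref{model}, with $a=a_i$ and $b=a_j$, inside a small ball that misses the other walls.

\begin{prop}\label{fill}
After finitely many models are inserted in disjoint balls, the field $Z$ extends from a neighbourhood of $\partial D$ to a nowhere zero field on $D$ that is adapted to all the resulting walls $A'_1,\ldots,A'_k$. The same models can be used at arbitrarily small scales.
\end{prop}

\begin{proof}
Extend $Z$ to $D$ so that it crosses every $A_i$ positively. For $\sigma\in\{\pm\}^k$, let $I(\sigma)$ be its index in the orthant where $a_i$ has sign $\sigma_i$ for all $i$.

Fix $i$. By Proposition \ref{start}(i) and convexity, there is another extension that crosses $A_i$ positively and on which $du$ is positive. This extension has no zeros, and it is homotopic to $Z$ without zeros on $\partial D\cup A_i$. Consequently,
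\begin{equation}\label{sums}
\sum_{\sigma_i=+}I(\sigma)=\sum_{\sigma_i=-}I(\sigma)=0\qquad(i=1,\ldots,k).
\end{equation}

Choose a point of $A_i\cap A_j$ at which the other $k-2$ functions $a_l$ have prescribed nonzero signs. By convexity we may assume that $Z=\partial_{a_i}+\partial_{a_j}$ near this point, without changing $I$. Inserting a model together with its vector field then adds $d\sigma_i\sigma_j$ to $I(\sigma)$ on the four adjacent orthants. This preserves \eqref{sums}.

Suppose that $\sigma$ has plus signs in two positions $i,j$. The above move changes $I(\sigma)$ by either of $\pm1$, and otherwise affects only sign vectors with fewer plus signs. By descending induction we can make $I$ vanish on all vectors with at least two plus signs. By \eqref{sums}, it then vanishes identically.

Each modified orthant is connected, by Lemma \ref{model}(ii). Hopf's theorem now removes all zeros without changing the field on the walls or near $\partial D$. The scales of the models played no role.
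\end{proof}

\section{Pullbacks of flows and polynomial foliations}\label{final}

We first realize the walls of Proposition \ref{fill} by a map on $M$, and then pass to polynomials.

\begin{proof}[Proof of Theorem \ref{flow}]
Take $(g,\nu)$ from Proposition \ref{start} and apply Proposition \ref{fill} in every ball $D$. This gives a nowhere zero field $Z$ on $\R^m$. The constructions over different balls are independent, so we describe them for one ball. Fix a smooth cutoff function $\rho:\ball^p\to[0,1]$ with compact support, equal to $1$ near the origin.

\noindent{\sc Step 1. Moving the folds.} Let $\varphi^i_t$, $0\leq t\leq1$, be the isotopy that carries $A_i$ to $A'_i$. Put
$$
g_t(w,x):=\varphi^i_{t\rho(x)}(g(w,x))\quad\text{on }U_i,
$$
and $g_t:=g$ elsewhere. As the scale of the models tends to zero, $d\varphi^i_t$ and its inverse remain bounded, while $\partial_t\varphi_t^i$ tends uniformly to zero. The map $g$ is uniformly submersive on the support of $d\rho$. Hence for a sufficiently small scale, which we now fix, $g_t$ has the same critical points as $g$.

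We coorient $g_t$ by $d\varphi^i_{t\rho(x)}(\nu)$. Over $D$, the critical values of $g_1|_{U_i}$ form the cooriented wall $A'_i$.

\noindent{\sc Step 2. Realizing the gates.} Gates occur only if $q\leq3$, and then $p\geq3$. We first prepare $Z$. Precompose it with a continuous map close to the identity, supported near the rim of a gate, that fixes the wall $\{a=0\}$ and collapses short $a$-segments onto it. Then $Z$ is independent of $a$ near the rim. The conditions imposed there by any other wall are strict inequalities, so $Z$ remains adapted. Do this for every gate.

Along a gate, $Z$ is never a nonpositive multiple of $\Theta$. We can therefore choose a cutoff function $\kappa$, equal to $1$ near the gate and supported in its model ball, such that the segment from $Z$ to $\Theta$ avoids zero on the support of $\kappa$.

Let $\delta>0$ be small. For a gate on $A'_i$, the map $g_1$ equals $\id_C\times e$ near $C\times K_\delta\subset U_i$, where $e$ is the standard fold for $Q_i$. We require that $e(K_\delta)\subset R_\delta$, that $\rho=1$ for $|x|\leq\delta$, and that $\kappa=1$ on $C\times R_\delta$. By the preparation of $Z$, we may also require that on $C\times R_\delta$
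\begin{equation}\label{box}
da(Z)<0\ \text{ for }|s|<1,\qquad Z\text{ is tangent to }C\ \text{ for }1\leq|s|\leq2.
\end{equation}
Without changing the conormals, assume that $g_1$ is cooriented by $\partial_a$ near $C\times K_\delta$. Replace $\id_C\times e$ by the cooriented map $\id_C\times e'$ of Lemma \ref{reverse}. Doing this at all gates gives a cooriented map $g_2$.

The conormals at the critical points in $C\times K_\delta$ vanish on $TC$. By \eqref{box} and Lemma \ref{reverse}(iii), the field $Z$ is nonnegative for $g_2$. It is positive except at the critical points in $C\times K_\delta$ that lie over the thickened rim $\{1\leq|s|\leq2,\ |a|\leq\delta\}$. For small $\delta$, the thickened rims of different gates are disjoint.

Near each thickened rim, add to $Z$ a small positive multiple of the field $Y$ of Lemma \ref{reverse}(iv), cut off away from the other thickened rims. This gives positivity at the remaining critical points. Positivity at the critical points of the other charts persists by compactness. We obtain a nowhere zero positive field $Z'$ with
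$$
[g_2,Z'\circ g_2]=[g_2,Z\circ g_2].
$$
After smoothing $Z'$, the map $g_2$ is transverse to its orbits. It remains to arrange that this class is $[g,\nu]$.

\noindent{\sc Step 3. Undoing the modifications formally.} Let $\Zz$ be the space of nowhere zero fields on $D$ that agree with $Z$ on $\partial D$. Let $H=(H_1,\ldots,H_k)$ be paths $[0,1]\to\Zz$ with a common initial point $H(0)$. If $g'$ is $g_2$ or one of the maps $g_t$, define a continuous nowhere zero map on $M$ by
$$
\zeta:=\begin{cases}
H_i(\rho(x))\circ g'&\text{on }U_i\cap g^{-1}(D),\\
H(0)\circ g'&\text{on the rest of }g^{-1}(D),\\
Z\circ g&\text{over the complement of the balls.}
\end{cases}
$$
This map is nonnegative provided that each endpoint $H_i(1)$ is nonnegative for $g'|_{U_i}$. In that case we write $[g';H]:=[g',\zeta]$. Deforming or prolonging the paths does not change this class, as long as the endpoint condition is maintained.

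For the constant paths at $Z$ we have $[g_2;H]=[g_2,Z\circ g_2]$. We make four changes, none of which alters the class.
\begin{itemize}
\item[(a)] At each gate of $A'_i$, prolong $H_i$ along the segment from $Z$ to $(1-\kappa)Z+\kappa\Theta$. There are no zeros, by the choice of $\kappa$. Nonnegativity persists because the relevant conormals vanish on $\Theta$.
\item[(b)] Replace $g_2$ by $g_1$. On $C\times K_\delta$ we now have $\zeta=\Theta$. Use the product of $\id_C$ with the formal homotopy of Lemma \ref{reverse}(ii), covering the linear homotopy from $e'$ to $e$. All its conormals vanish on $\Theta$, so $\zeta$ stays nonnegative.
\item[(c)] At each gate of $A'_i$, prolong $H_i$ by adding a small positive multiple of $\kappa\partial_a$. The endpoint now crosses all of $A'_i$ positively.
\item[(d)] Let $t$ decrease from $1$ to $0$. Replace $g_1$ by $g_t$, and prolong $H_i$ by pushing its endpoint forward with $\varphi^i_t\circ(\varphi^i_1)^{-1}$.
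\end{itemize}
We conclude that $[g_2,Z\circ g_2]=[g;H]$. Here $H_i$ joins $Z$ to a field $Z_i$ in the subspace $\Zz_i\subset\Zz$ of fields that cross $A_i$ positively. These paths change the fields only inside the model balls.

\noindent{\sc Step 4. Correcting the homotopy class.} Let $\Uu\subset\Zz$ be the convex set of fields on which $du$ is positive. As in Proposition \ref{fill}, each $\Uu\cap\Zz_i$ is nonempty and convex.

The components of $\Zz$ are classified by the difference class $\alpha\in\pi_m(\sph^{m-1})$ relative to $\Uu$. The restrictions to $A_i$ of fields in $\Zz_i$ lie in a convex set of nowhere zero fields. Hence the components of $\Zz_i$ are classified by the two difference classes $\alpha_i^\pm\in\pi_m(\sph^{m-1})$, relative to $\Uu\cap\Zz_i$, on the half-balls $\{\pm a_i\geq0\}$. On $\Zz_i$ we have $\alpha=\alpha_i^++\alpha_i^-$.

We are free to alter $Z$ by any element of $\pi_m(\sph^{m-1})$ in a small ball that misses the walls and the model balls. This does not affect the previous steps, and it alters every $Z_i$ in the same way. For each $i$, do this in the orthant where only $a_i$ is positive, so that $\alpha_i^+(Z_i)=0$. This leaves $\alpha_j^+(Z_j)$ unchanged for $j\neq i$. Then do it in the orthant where $a_1,\ldots,a_k$ are all negative, so that $\alpha(Z)=0$. Since $\alpha(Z_i)=\alpha(Z)$, all the classes $\alpha_i^\pm(Z_i)$ now vanish.

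We can therefore prolong each $H_i$ inside $\Zz_i$ until it ends in $\Uu\cap\Zz_i$. We can also prolong all the paths backwards along a common path, so that they start in $\Uu$. Each $H_i$ then defines an element of
$$
\pi_1(\Zz,\Uu)\cong\pi_{m+1}(\sph^{m-1}).
$$
Every element of this group is represented by a loop at $H_i(1)$ that changes the field only in a small ball disjoint from $A_i$. Such a loop lies in $\Zz_i$. After appending a suitable loop, we can deform $H_i$ into $\Uu$ with its endpoints fixed.

The resulting map $\zeta$ is nonnegative and satisfies $du(\zeta)>0$ on all of $M$. The same is true along the segment from $\zeta$ to $\nu$. Thus $[g;H]=[g,\nu]$, which is the class of $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $q=n-1$. Then $\tau$ is the common kernel of $q$ pointwise independent $1$-forms. Approximate them by restrictions of polynomial forms and take the wedge product. Its kernel is a line field close to $\tau$, and every smooth line field is integrable.

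In all other cases we have $q\geq4$ or $n-q\geq3$. Let $(g,Z)$ be given by Theorem \ref{flow}. By the Weierstrass theorem, there are a polynomial map $G:\R^N\to\R^m$ that is $C^1$-close to $g$ on $M$, and a polynomial vector field $X$ that is close to $Z$ on a large ball containing $g(M)$. Then $X$ has no zeros near $G(M)$, and $G|_M$ is transverse to its orbits. The pulled back foliation has tangent field close to $dg^{-1}(\R Z)$, hence homotopic to $\tau$. The form
$$
\omega:=G^*\big(\iota_X\,dz_1\wedge\cdots\wedge dz_m\big)
$$
has polynomial coefficients. Its restriction to $T_xM$ is the pullback of a volume form under the surjection $T_xM\to\R^m/\R X(G(x))$. It is therefore nonzero, and its kernel is the tangent space of the leaf through $x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spheres}]
The orthogonal complement of a foliation of codimension $q$ is a field of $q$-planes. For $2q\leq n$, the existence of such a field on $\sph^n$ implies that of $q$ independent vector fields \cite[\S27]{st}. The case $q=1$ is excluded by Haefliger's theorem (see Example \ref{haefliger}).

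Conversely, suppose that $\sph^n$ has $q\geq2$ independent vector fields. Then $n\equiv3\pmod4$ by \cite{ad}, and $n\geq2q$ forces $n\geq7$. Theorem \ref{main} applies to the orthogonal complement of these fields. The last assertion follows in the same way, because $\sph^7$ is parallelizable.
\end{proof}

\end{document}
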